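\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\Hp}{\mathcal H_p}
\newcommand{\Be}{\mathbb B_e}
\newcommand{\BdR}{\mathbb B_{\mathrm{dR}}}
\newcommand{\OB}{\mathcal O\mathbb B_{\mathrm{dR}}}
\DeclareMathOperator{\Har}{Har}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tay}{Tay}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
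\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[CM values of $p$-adic higher Green functions]{CM values of $p$-adic higher Green functions on Mumford curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $p$-adic counterpart of the Gross--Zagier algebraicity conjecture for higher Green functions on Shimura curves with \v{C}erednik--Drinfeld uniformization. For every relation among Hecke operators in weight $2k\geq4$, the value of the corresponding Green function at an individual pair of CM points is, up to a power of the discriminants, a rational multiple of the $p$-adic logarithm of an algebraic number. Earlier results concerned averages over Galois orbits.
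\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that the CM values of $p$-adic higher Green functions are logarithms of algebraic numbers.

Let $k\geq2$ be an integer and put $j=k-1$. Write $\mathsf P_i$ for the Legendre polynomials. Higher Green functions are built from the Legendre function of the second kind and a cross-ratio:
\begin{equation}\label{def Q}
\mathsf Q_j(t)=\frac12\mathsf P_j(t)\log\frac{t+1}{t-1}-\sum_{i=1}^j\frac{\mathsf P_{i-1}(t)\mathsf P_{j-i}(t)}{i},
\qquad
t(z,w)=1-\frac{2(z-w)(\bar z-\bar w)}{(z-\bar z)(w-\bar w)}.
\end{equation}
On the complex upper half plane, the Green function of weight $2k$ is a constant multiple of the sum of $\mathsf Q_j(t(z,\gamma w))$ over $\gamma\in\Gamma_0(N)$. Apply to it a Hecke operator which kills the cusp forms of weight $2k$, and evaluate at CM points of discriminants $D_1$ and $D_2$. Gross and Zagier \cite{GZ} conjectured that the result is $(D_1D_2)^{-j/2}$ times the logarithm of an algebraic number. The average over a Galois orbit was treated in \cite{GKZ}. Further cases are due to Zhang \cite{Zhang} (conditionally), Mellit \cite{Mellit}, Viazovska \cite{Via} and Bruinier--Ehlen--Yang \cite{BEY}. The conjecture for individual values was settled by Li \cite{Li} and Bruinier--Li--Yang \cite{BLY} by means of regularized theta lifts. For the relation with algebraic cycles see \cite{Mellit}, \cite{BF} and \cite{Du}.

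The formulas \eqref{def Q} make sense on the $p$-adic upper half plane $\Hp$ if $z$ and $w$ lie in the unramified quadratic extension $\Q_{p^2}$ of $\Q_p$, the bar is the Frobenius automorphism, and the logarithm is $p$-adic. In weight $2$ one obtains logarithms of $p$-adic theta functions, whose CM values were studied by Giampietro--Darmon \cite{GD} and Daas \cite{Daas}. In higher weight, $p$-adic Green functions were introduced by Hassan \cite{Hassan} for real quadratic points, and by Bordignon and Hassan \cite{BH} on Shimura curves, in connection with $p$-adic heights of Heegner cycles. It is proved in \cite{BH} that certain averages over the Galois orbit of a pair of CM points are proportional to the logarithm of a rational number. To our knowledge the algebraicity of the individual values was open. It is not a question about prime factorizations alone, because the fields involved have many units.

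We now fix the setting. Let $p$ be a prime and let $N=N^+N^-$ be prime to $p$, where $(N^+,N^-)=1$ and $N^-$ is a product of an odd number of distinct primes. Let $B$ be the definite quaternion algebra of discriminant $N^-$, with reduced norm $\nr$, and let $R$ be an Eichler $\Z[1/p]$-order of level $N^+$ in $B$. Identify $B\otimes\Q_p$ with $\mathrm M_2(\Q_p)$, and let $\Gamma\subseteq\SL_2(\Q_p)$ be the group of elements of norm $1$ in $R$. Fix an embedding $\bar\Q\hookrightarrow\C_p$ and a branch $\log_p$ of the logarithm with $\log_p(p)\in\Q_p$.

We call the elements of $\Q_{p^2}-\Q_p$ \emph{quadratic points}. For a finitely supported sequence $c=(c_m)_{m\geq1}$ of rational numbers and quadratic points $z,w$, put
\[
G_c(z,w)=\sum_{m\geq1}c_m\,m^{j}\sum_{x\in R,\ \nr(x)=m}\mathsf Q_j\bigl(t(z,xw)\bigr).
\]
We require that $z\neq xw,x\bar w$ for all $x$ with $c_{\nr(x)}\neq0$, and we then say that $(z,w)$ is \emph{regular} for $c$. The series converges, since $|t(z,xw)|\to\infty$ and $\mathsf Q_j$ is given near $\infty$ by a power series in $1/t$ without constant term. We say that $c$ is a \emph{Hecke relation} if $\sum c_ma_m(f)=0$ for every $f\in S_{2k}(\Gamma_0(Np))$ which is new at all primes dividing $N^-p$.

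A quadratic point is a \emph{CM point} if it is fixed by a non-scalar element of $B^\times$. This element generates an imaginary quadratic field, which meets $R$ in $\cO[1/p]$ for a unique order $\cO$ maximal at $p$. The discriminant and the ring class field of the point are those of $\cO$.

\begin{theorem}\label{intro main}
Let $c$ be a Hecke relation, and let $(z_1,z_2)$ be a pair of CM points which is regular for $c$. Let $D_1,D_2$ be their discriminants and $H$ the compositum of their ring class fields. There are $\alpha\in H^\times$ and an integer $n\geq1$, both independent of the branch of the logarithm, such that
\[
(D_1D_2)^{(k-1)/2}\,G_c(z_1,z_2)=\frac1n\log_p\alpha .
\]
\end{theorem}

The discriminants need not be fundamental or coprime, and the two CM fields may coincide.

Theorem \ref{intro main} combines two results about an \'etale cohomology class. The Mumford curve $\Gamma\backslash\Hp$ is a Shimura curve $\cX$, and it carries a $p$-adic local system $\W$ of rank $2k-1$. A Hecke relation $c$ determines a class $\xi_c$ in $H^1$ of an open part of $\cX\times\cX$, with coefficients in $\Hom(\W,\W)(1)$. Its value at $(z_1,z_2)$, paired with the classes of the two CM cycles, is an element $\alpha(z_1,z_2)$ of $H^1(L,\Q_p(1))$ for a number field $L$. A priori it lies only in a $p$-adic completion of $L^\times$.

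\begin{theorem}\label{intro Kummer}
The class $\alpha(z_1,z_2)$ is the Kummer class of an element of $H^\times\otimes\Q$.
\end{theorem}

This is Theorem \ref{thm Kummer}. We deduce it from Theorem \ref{thm algebraicity}, which concerns orthogonal Shimura varieties. We move the CM point inside a Shimura subvariety attached to $\Q(\sqrt{D_1D_2})$, along which the class comes from a rational function up to a constant. The use of such subvarieties is due to Li \cite{Li}, in an analytic setting. We remove the constant by taking differences over Niemeier lattices. This device is the embedding trick of Borcherds \cite{Borcherds}, which Howard and Madapusi Pera \cite{HM} applied to the arithmetic of Borcherds products.

\begin{theorem}\label{intro reciprocity}
With the normalizations of \S\ref{sub CM},
\[
\log_p\frac{\alpha(z_1,z_2)\,\alpha(\bar z_1,\bar z_2)}{\alpha(z_1,\bar z_2)\,\alpha(\bar z_1,z_2)}
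=2(-1)^k\binom{2k-2}{k-1}^{-1}(D_1D_2)^{(k-1)/2}\,G_c(z_1,z_2).
\]
\end{theorem}

This is Theorem \ref{thm reciprocity}. The main tool is the $p$-adic Shimura--Maass operator of Franc \cite{Franc}. Longo \cite{Longo} showed that it comes from splitting the Hodge filtration by its Frobenius conjugate, and that it relates the components of a Coleman primitive. We prove in Proposition \ref{prop local} that the logarithm of any \'etale class with coefficients in $\W(1)$ is a Shimura--Maass derivative of a Coleman function. Since $z$ and $\bar z$ behave as independent variables, this function is unique. The uniqueness allows us to glue it, to find its singularities, and to identify its derivative with a Poincar\'e series.

We close with the limits of the result. The proof gives no useful bound for $n$, and we do not compare $\alpha$ with the numbers produced by the archimedean Green function of $\cX$. CM points for fields ramified at $p$ lie outside the domain of $G_c$ and are not considered.

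\section{Special divisors with coefficients}\label{sec divisors}

In this section we attach an \'etale class to each relation among Fourier coefficients of cusp forms, and we define its values at algebraic points. We write $\{g\}$ for the Kummer class of an invertible function $g$ in $H^1(-,\Q_p(1))$.

\subsection{Orthogonal Shimura varieties}
Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$, and let $M\subseteq V$ be an even lattice with dual $M^\vee$. We assume that $n\geq3$, or that $V$ is an indefinite quaternion algebra with its reduced norm. Let $\D$ be the Hermitian domain of negative planes in $V_\R$. Let $X_M$ be its quotient by a neat congruence subgroup of $\SO(V)(\Q)\cap\SO(V)(\R)^+$ which preserves $M$ and acts trivially on $M^\vee/M$. It is a geometric component of a Shimura variety, and has a canonical model over a number field $L$ \cite{Deligne}. We shrink the group and enlarge $L$ whenever convenient. A point of $\D$ is \emph{algebraic} if its image lies in $X_M(\bar\Q)$.

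A rational representation $E$ of $\SO(V)$ defines an \'etale local system on $X_M$ whose fiber at each point of $\D$ is $E\otimes\Q_p$. This construction is compatible with morphisms of Shimura data and with Hecke translations. In particular, a vector fixed by the group of a Shimura subdatum gives a section over the corresponding Shimura subvariety.

Let $\Har_d(V)$ be the $\Q$-space of homogeneous harmonic polynomials of degree $d$ on $V$, and let $\E_d$ be the local system attached to its dual. A vector $x\in V$ defines the functional $\ev_x:P\mapsto P(x)$. If $Q(x)>0$, then $\ev_x$ gives a section of $\E_d$ along the smooth divisor $\D_x=\{z\in\D:z\perp x\}$. We put $\kappa_d(V)=d+\frac12\dim V$.

\subsection{Relations}
Let $\mathcal F$ be the space of formal series $g=\sum a_g(m,\mu)q^me_\mu$ with rational coefficients, where $\mu\in M^\vee/M$, $m\in Q(\mu)+\Z$ and $m>0$. Let $S_\kappa\subseteq\mathcal F$ be the subspace of cusp forms of weight $\kappa$ for the Weil representation of $M$. By \cite{McGraw}, it spans the space of complex cusp forms. A \emph{relation of weight $\kappa$} is a finitely supported family $c(m,\mu)$ of rational numbers such that $c(g)=\sum c(m,\mu)a_g(m,\mu)$ vanishes for all $g\in S_\kappa$. These notions do not change if we add to $M$ a positive definite even unimodular lattice. Let $\Delta$ be the Ramanujan cusp form.

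\begin{lemma}\label{lemma lift}
Let $c$ be a relation of weight $\kappa$ and let $s\geq1$. There is a relation $c'$ of weight $\kappa+12s$ such that $c'(\Delta^sg)=c(g)$ for all $g\in\mathcal F$.
\end{lemma}

\begin{proof}
The formula defines $c'$ on $\Delta^s\mathcal F=q^s\mathcal F$, and $c'$ vanishes on $\Delta^s\mathcal F\cap S_{\kappa+12s}=\Delta^sS_\kappa$. Extend it to a linear form on $\mathcal F$ which vanishes on $S_{\kappa+12s}$. It kills $q^i\mathcal F$ for large $i$, so it is finitely supported.
\end{proof}

Let $\Lambda$ be a positive definite even unimodular lattice and put $V'=V\oplus\Lambda_\Q$. For a polynomial $r(m,\lambda)$ on $\Q\times\Lambda_\Q$ and a finitely supported family $c'$, define
\[
(r_\Lambda^*c')(m,\mu)=\sum_{\lambda\in\Lambda}c'(m+Q(\lambda),\mu)\,r(m,\lambda)\qquad(m>0).
\]

\begin{lemma}\label{lemma brackets}
Suppose that $P(x)r(Q(x),\lambda)$ lies in $\Har_d(V')$ for one non-zero $P\in\Har_a(V)$. Then this holds for all $P\in\Har_a(V)$, and $r_\Lambda^*$ takes relations of weight $\kappa_d(V')$ to relations of weight $\kappa_a(V)$.
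\end{lemma}

\begin{proof}
Write $r=\sum_ih_i(\lambda)r_i(m,Q(\lambda))$, with $h_i$ linearly independent harmonic polynomials of degrees $b_i$. Put $\kappa=\kappa_a(V)$ and $\kappa_i=b_i+\frac12\operatorname{rank}\Lambda$. The Laplacian of $Pr$ vanishes if and only if each $r_i(m,m')$ is killed by
\[
m\,\partial_m^2+\kappa\,\partial_m+m'\partial_{m'}^2+\kappa_i\,\partial_{m'} .
\]
This condition does not involve $P$. Its homogeneous solutions of degree $\nu$ are the multiples of
\[
\sum_l(-1)^l\binom{\kappa+\nu-1}{\nu-l}\binom{\kappa_i+\nu-1}{l}m^l(m')^{\nu-l},
\]
which is the symbol of the $\nu$-th Rankin--Cohen bracket \cite{Cohen}. Hence $(r_\Lambda^*c')(g)$ is the value of $c'$ on a linear combination of brackets of $g$ with the theta series $\sum_\lambda h_i(\lambda)q^{Q(\lambda)}$. For $g\in S_\kappa$ these brackets are cusp forms of weight $\kappa_d(V')$.
\end{proof}

\subsection{The class of a relation}
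Let $d\geq1$ and let $c$ be a relation of weight $\kappa_d(V)$. For $x\in M^\vee$ put $c(x)=c(Q(x),x+M)$ if $Q(x)>0$, and $c(x)=0$ otherwise. The locally finite sum
\[
Z(c)=\sum_{x\in M^\vee}c(x)\,\D_x\otimes\ev_x
\]
descends to a divisor on $X_M$ with coefficients in $\E_d$. Let $U$ be the complement in $X_M$ of the images of the $\D_x$ with $c(x)\neq0$.

A class in $H^1$ of an open subset of a smooth variety, with coefficients in $\E(1)$ for a local system $\E$ on the whole variety, has a residue along each prime divisor. It is obtained by restriction to inertia, and the residue of $\{g\}\otimes e$ is $\ord(g)e$. By purity of the branch locus, a class without residues extends to the whole variety.

\begin{proposition}\label{prop class}
We have $H^1(X_M,\E_d(1))=0$, and there is a unique class $\xi_M(c)$ in $H^1(U,\E_d(1))$ whose divisor of residues is $Z(c)$.
\end{proposition}

\begin{proof}
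The groups $H^0$ and $H^1$ of $X_M(\C)$ with coefficients in $\E_d$ vanish. For $H^0$ this follows from Zariski density. For $H^1$ and $n\geq3$ it holds because $\SO(n,2)$ is simple of real rank $2$ \cite[Chapter IX]{Margulis}. In the quaternionic case a finite cover of $X_M$ is a product of two curves, the complexified coefficients are $\Sym^d\boxtimes\Sym^d$, and one applies the K\"unneth formula.

We use the theorem of Funke and Millson \cite{FM} in genus one. It says that the classes in $H^2(X_M(\C),\Har_d(V)^\vee\otimes\C)$ of the cycles
\[
\sum_{x\in\mu+M,\ Q(x)=m}\D_x\otimes\ev_x
\]
are the coefficients of a cusp form of weight $\kappa_d(V)$ for the Weil representation. Thus $Z(c)$ is homologous to zero. By the Gysin sequence there is a unique class in $H^1(U_{\bar\Q},\E_d(1))$ with residues $Z(c)$. It is invariant under $\Gal(\bar\Q/L)$, because its residues are. Since $H^0$ vanishes, the Hochschild--Serre sequence identifies $H^1$ over $L$ with the invariants in $H^1$ over $\bar\Q$, both for $U$ and for $X_M$.
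\end{proof}

\subsection{Values at algebraic points}
For a number field $L$, Kummer theory embeds $L^\times\otimes\Q$ in $H^1(L,\Q_p(1))$. Define the $\Q$-vector space
\[
\mathcal Q=\varinjlim_L\ H^1(L,\Q_p(1))/(L^\times\otimes\Q).
\]

Let $z\in\D$ be algebraic. Let $\cO_z$ be the henselian local ring of $X_M$ at the corresponding $L$-point, and $\mathcal K_z$ its fraction field. The fundamental group of $\cO_z$ is $\Gal(\bar\Q/L)$, and the Kummer class of a unit of $\cO_z$ is that of its value at $z$. For each of the finitely many $x\perp z$ with $c(x)\neq0$, choose an equation $s_x\in\cO_z$ of the branch $\D_x$. By purity there is a unique $\xi_z\in H^1(L,\E_{d,z}(1))$ such that
\begin{equation}\label{expansion}
\xi_M(c)=\xi_z+\sum_{x\perp z}c(x)\{s_x\}\otimes\ev_x\qquad\text{in }H^1(\mathcal K_z,\E_d(1)).
\end{equation}
Let $P\in\Har_d(V)$ be fixed by the Galois action on the fiber at $z$. We define
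\[
\Phi_M(z,P,c)=\xi_z(P)\in\mathcal Q.
\]
This does not depend on the $s_x$, because the numbers $c(x)P(x)$ are rational. It is linear in $c$. If $z$ lies over $U$, then $\xi_z$ is simply the restriction of $\xi_M(c)$ to $z$.

We will need to restrict $\xi_M(c)$ to subvarieties which do not meet $U$.

\begin{lemma}\label{lemma specialization}
Let $f:Y\to X_M$ be a morphism from a smooth geometrically connected variety over $L$. There is a class $\xi_Y$ on a dense open subset of $Y$, with coefficients in $f^*\E_d(1)$, with the following property. For every $y\in Y(\bar\Q)$ with image $z$ we have
\[
\xi_Y=\xi_z+\sum_{x\perp z}c(x)\{s_x^Y\}\otimes\ev_x\qquad\text{in }H^1(\mathcal K_y,f^*\E_d(1)),
\]
where $s_x^Y\in\mathcal K_y^\times$, and $s_x^Y=f^*s_x$ whenever $f^*s_x\neq0$.
\end{lemma}

\begin{proof}
Consider a discretely valued field of residue characteristic zero, a uniformizer $\pi$, and unramified coefficients. Taking the residue of the cup product with $\{\pi\}$ gives a specialization map from $H^1$ of the field to $H^1$ of the residue field. It is the usual restriction on unramified classes, and it sends $\{\pi^iu\}\otimes e$ to $\{\bar u\}\otimes e$ for a unit $u$.

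Pull back $\xi_M(c)$ to $Y\times X_M$, and identify $Y$ with the graph of $f$. Choose a regular system of parameters in the local ring of $Y\times X_M$ at the generic point of $Y$. Define $\xi_Y$ by specializing successively along these parameters. Each step can be performed on a dense open subset and commutes with \'etale base change. We may therefore compute $\xi_Y$ on the henselization of $Y\times X_M$ at $(y,z)$, where the claim follows from \eqref{expansion}.
\end{proof}

\section{Algebraicity of the \'etale values}\label{sec algebraicity}

We now prove that $\Phi_M(z,P,c)$ vanishes for the points and polynomials which occur in Theorem \ref{intro Kummer}.

\subsection{Adding a unimodular lattice}
Let $\Lambda$ and $r$ be as in Lemma \ref{lemma brackets}, and put $M'=M\oplus\Lambda$. The domain $\D$ is contained in the domain $\D'$ of $V'$.

\begin{proposition}\label{prop restriction}
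Let $a\geq1$, let $z\in\D$ be algebraic, and let $P\in\Har_a(V)$ be Galois invariant at $z$. For every relation $c'$ of weight $\kappa_d(V')$ we have
\[
\Phi_{M'}(z,Pr,c')=\Phi_M(z,P,r_\Lambda^*c').
\]
\end{proposition}

\begin{proof}
The map $P\mapsto Pr$ is $\SO(V)$-equivariant. Its transpose is a morphism from the restriction of $\E_d$ to $X_M$ to the local system $\E_a$, and it sends $\ev_{(x,\lambda)}$ to $r(Q(x),\lambda)\ev_x$. Apply Lemma \ref{lemma specialization} to $\xi_{M'}(c')$ and $X_M\to X_{M'}$, and then apply this morphism.

In the resulting local expansions the terms with $x=0$ disappear, since $a\geq1$. If $x\neq0$, the divisor $\D'_{(x,\lambda)}$ meets $\D$ transversally along $\D_x$, so $s_{(x,\lambda)}$ restricts to an equation of $\D_x$. The class we obtain therefore has residues $Z(r_\Lambda^*c')$, and it equals $\xi_M(r_\Lambda^*c')$ by Proposition \ref{prop class}. It remains to compare the expansions at $z$.
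\end{proof}

\subsection{Shimura subvarieties}
Let $F$ be $\Q$ or a real quadratic field. An \emph{$F$-structure} on $V$ is an orthogonal decomposition $V=V_0\oplus V_1$ with $V_1$ positive definite, together with an action of $F$ on $V_0$ by self-adjoint operators, such that one of the eigenspaces of $F$ in $V_0\otimes\R$ contains a negative plane. Let $\D_F\subseteq\D$ be the set of negative planes in this eigenspace.

On $V_0$ we have $Q=\tr_{F/\Q}\circ\, Q_F$ for a unique quadratic form $Q_F$ over $F$. The domain $\D_F$ belongs to a Shimura subdatum with group $\Res_{F/\Q}\SO(V_0,Q_F)$. We say that a polynomial $P(x_0,x_1)$ on $V$ is \emph{$F$-invariant} if it is fixed by $\Res_{F/\Q}\mathrm O(V_0,Q_F)$. Equivalently, it is a polynomial in the coordinates of $Q_F(x_0)$ and of $x_1$. Such a polynomial is Galois invariant at every algebraic point of $\D_F$.

\begin{proposition}\label{prop constant}
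Assume $\dim_FV_0\geq5$, and let $P\in\Har_d(V)$ be $F$-invariant. Then $\Phi_M(z,P,c)$ takes the same value at all algebraic points $z\in\D_F$.
\end{proposition}

\begin{proof}
Let $Y\to X_M$ be the connected Shimura variety with domain $\D_F$. Evaluating the class of Lemma \ref{lemma specialization} on $P$ gives $\xi_Y(P)\in H^1(U_Y,\Q_p(1))$ for a dense open $U_Y\subseteq Y$. By the local expansions, its residues along the prime divisors of $Y$ are rational numbers.

The Picard group of $U_Y$ is finitely generated, by the theorems of Mordell--Weil and N\'eron--Severi. The Kummer sequence therefore gives
\[
H^1(U_Y,\Q_p(1))/H^1(L,\Q_p(1))=\bigl(\cO(U_Y)^\times/L^\times\bigr)\otimes\Q_p.
\]
As $\dim Y\geq3$, the Baily--Borel boundary of $Y$ has codimension at least $2$. So $\cO(Y)^\times=L^\times$, and $\cO(U_Y)^\times/L^\times$ injects into the group of divisors of $Y$. The rationality of the residues now shows that $\xi_Y(P)=\beta+\{\Psi\}$, with $\beta\in H^1(L,\Q_p(1))$ and $\Psi\in\cO(U_Y)^\times\otimes\Q$.

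At an algebraic point $z$ we get $\xi_z(P)-\beta=\{\Psi\}-\sum c(x)P(x)\{s_x^Y\}$. The right side is the Kummer class of an element of $\mathcal K_y^\times\otimes\Q$, where $y$ is the image of $z$ in $Y$. This element has trivial divisor, so its class is that of its value at $y$. Hence $\Phi_M(z,P,c)$ is the image of $\beta$ in $\mathcal Q$.
\end{proof}

\subsection{Niemeier lattices}

\begin{lemma}\label{lemma Niemeier}
There exist a positive definite rational quadratic space $V_2$ of dimension $192$ with a self-adjoint action of $F$, even unimodular lattices $\Lambda_0,\dots,\Lambda_8$ in $V_2$, and rational numbers $n_0,\dots,n_8$, such that:
\begin{enumerate}
\item $\sum n_i=0$ and $\sum n_i\theta_{\Lambda_i}=\Delta^8$, where $\theta$ denotes the theta series;
\item $\Lambda_i=g_i\Lambda_0$ for a finite adelic point $g_i$ of $\Res_{F/\Q}\Spin(V_2,Q_F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
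There are even unimodular lattices $N_0,\dots,N_8$ of rank $24$ with distinct numbers $\rho_i$ of roots, $N_0$ being the Leech lattice \cite[Chapter 16]{CS}. They lie in one genus. This genus is a single spinor genus, since the local spinor norms contain all units. So we may take $N_i=g_iN_0$, with $g_i$ a finite adelic point of $\Spin(N_0\otimes\Q)$.

Put $\Lambda_i=N_i\otimes\Z^8$. Then $\theta_{\Lambda_i}=(\theta_{N_0}+\rho_i\Delta)^8$. Choose the $n_i$ such that $\sum n_i\rho_i^e$ equals $0$ for $0\leq e\leq7$ and $1$ for $e=8$. This gives (1).

If $F=\Q(\sqrt{d_F})$ is quadratic, choose a rational Hamilton quaternion of norm $d_F$, and let $A$ be the matrix of multiplication by it. The symmetric matrix $\left(\begin{smallmatrix}0&A\\A^t&0\end{smallmatrix}\right)$ has square $d_F$. It defines a self-adjoint action of $F$ on $\Q^8$, and hence on $V_2=N_0\otimes\Q^8$. In all cases the action of $\Spin(N_0\otimes\Q)$ on $V_2$ commutes with $F$. Since this group is simply connected, it maps to $\Res_{F/\Q}\Spin(V_2,Q_F)$, which gives (2).
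\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm algebraicity}
Let $V$ have an $F$-structure, let $d\geq1$, and let $P\in\Har_d(V)$ be $F$-invariant. Then $\Phi_M(z,P,c)=0$ for every algebraic $z\in\D_F$ and every relation $c$ of weight $\kappa_d(V)$.
\end{theorem}

\begin{proof}
We first assume that $P$ has \emph{mean zero}, by which we mean that its average over the compact group $\mathrm O(V_1\otimes\R)$ vanishes. We argue by induction on $d$.

Let $V_2$, $\Lambda_i$ and $n_i$ be as in Lemma \ref{lemma Niemeier}. Put $V'=V\oplus V_2$ and $M_i=M\oplus\Lambda_i$. The decomposition $V'=(V_0\oplus V_2)\oplus V_1$ is an $F$-structure. In the expression of $P$ replace $Q_F(x_0)$ by $Q_F(x_0)+Q_F(\lambda)$, where $\lambda\in V_2$, and let $P'\in\Har_d(V')$ be the harmonic projection of the result. Then $P'$ is $F$-invariant and has mean zero, and its restriction to $V$ is congruent to $P$ modulo $Q$.

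Decomposing $P'$ under $\mathrm O(V)$, we obtain
\[
P'(x,\lambda)=P(x)+\sum_lP_l(x)\,r_l(Q(x),\lambda),\qquad P_l\in\Har_{a_l}(V),\quad a_l<d.
\]
We choose this expression with as few terms as possible. Then the $P_l$ of a given degree are linearly independent, and so are the corresponding $r_l$. It follows that each term is harmonic, and that each $P_l$ is $F$-invariant of mean zero. In particular $a_l\geq1$.

By Lemma \ref{lemma lift} there is a relation $c'$ of weight $\kappa_d(V')=\kappa_d(V)+96$ with $c'(\Delta^8g)=c(g)$. Proposition \ref{prop restriction} and the induction hypothesis give
\[
\Phi_{M_i}(z,P',c')=\Phi_M(z,P,c_i),\qquad\text{where }c_i(g)=c'(\theta_{\Lambda_i}g).
\]
Since $\sum n_ic_i=c$, we get
\begin{equation}\label{difference}
\Phi_M(z,P,c)=\sum_in_i\,\Phi_{M_i}(z,P',c').
\end{equation}

The element $g_i$, acting trivially on $V$, takes $M_0$ to $M_i$ and induces the identity of $M^\vee/M$. The group $\Spin(V_0\oplus V_2,Q_F)$ is non-compact at one real place. By strong approximation it has an $F$-point $h_i$ with the same two properties. This element preserves $\D'_F$ and $P'$. Translation by $h_i$ and Proposition \ref{prop constant} show that
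\[
\Phi_{M_i}(z,P',c')=\Phi_{M_0}(h_i^{-1}z,P',c')=\Phi_{M_0}(z,P',c').
\]
As $\sum n_i=0$, the sum \eqref{difference} vanishes.

Now let $P$ be arbitrary. There is a rational harmonic polynomial $r$ of degree $8$ on the lattice $E_8$ such that $\sum r(\lambda)q^{Q(\lambda)}=\Delta$; one may take a multiple of the zonal polynomial of a root. By Lemma \ref{lemma lift} we can write $c=r_{E_8}^*c'$ for a relation $c'$ of weight $\kappa_d(V)+12$. Proposition \ref{prop restriction} gives $\Phi_M(z,P,c)=\Phi_{M\oplus E_8}(z,Pr,c')$. For the $F$-structure $V_0\oplus(V_1\oplus E_8\otimes\Q)$, the polynomial $Pr$ is $F$-invariant of mean zero, and the first case applies.
\end{proof}

\section{The Shimura--Maass operator and \'etale classes}\label{sec local}

This section is local. We view $\Hp$ as a rigid space over the completion $K$ of the maximal unramified extension of $\Q_p$.

\subsection{The operator}
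Let $W$ be the space of polynomials over $\Q_p$ of degree at most $2j$ in a variable $T$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(\Q_p)$ and a function $\phi$, put
\[
(\phi|\gamma)(z)=\det(\gamma)^{-j}(cz+d)^{2j}\phi(\gamma z).
\]
Then $\gamma A=A|\gamma^{-1}$ is an action on $W$. It preserves the symmetric pairing determined by $\langle A,(T-z)^{2j}\rangle=A(z)$. For a quadratic point $z$ put
\[
b_z(T)=\frac{(T-z)(T-\bar z)}{z-\bar z}.
\]
We have $b_{\bar z}=-b_z$ and $b_{\gamma z}^j=\gamma b_z^j$.

For a locally analytic function $\phi$, let $\Tay_z\phi$ be its Taylor polynomial of order $2j$ at $z$. For quadratic $z$ we define
\begin{equation}\label{def D}
\cD\phi(z)=\langle\Tay_z\phi,b_z^j\rangle=\sum_{i=0}^j(-1)^i\binom ji\frac{(2j-i)!}{(2j)!}\,\frac{\phi^{(i)}(z)}{(z-\bar z)^{j-i}}.
\end{equation}
The second expression results from expanding $(T-\bar z)^j$ in powers of $T-z$. Up to a rational factor, $\cD$ is the $j$-th iterate of the operators $\frac{\partial}{\partial z}+\frac{\kappa}{z-\bar z}$ of \cite{Franc}, going from weight $-2j$ to weight $0$. The first expression is its description through the Frobenius conjugate of the Hodge filtration, as in \cite{Longo}. It shows that
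\begin{equation}\label{covariance}
\cD(\phi|\gamma)(z)=\cD\phi(\gamma z).
\end{equation}
From \eqref{def D} we also get
\[
C:=\langle b_z^j,b_z^j\rangle=(-1)^j\binom{2j}{j}^{-1}.
\]

\subsection{Coleman functions}
A \emph{standard affinoid} is the complement $S$ in $\mathbb P^1$ of finitely many disjoint open discs with centers in $\mathbb P^1(K)$ and radii in $|K^\times|$, such that $S$ is contained in $\Hp$ and contains a quadratic point. Let $\mathcal C(S)$ be the space of functions on $S(\C_p)$ of the form
\begin{equation}\label{Coleman}
\phi=\phi_0+\sum_iA_i\log_pg_i,\qquad\phi_0\in\cO(S),\quad A_i\in W\otimes K,\quad g_i\in\cO(S)^\times.
\end{equation}
After changing $\phi_0$ and the $A_i$, one may take $g_i=z-a_i$, with one point $a_i$ in each omitted disc not containing $\infty$.

For $\phi$ as in \eqref{Coleman}, both $\phi^{(2j+1)}$ and $\Tay_z\phi-\sum A_i\log_pg_i(z)$ are rigid analytic in $z$. For $A\in W\otimes K$ we have
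\begin{equation}\label{primitive}
\frac{d}{dz}\langle\Tay_z\phi,A\rangle=\frac{\phi^{(2j+1)}(z)A(z)}{(2j)!}.
\end{equation}
Thus $\langle\Tay_z\phi,A\rangle$ is a Coleman primitive of the right side. If $z$ and $\bar z$ lie in $S$, we obtain
\begin{equation}\label{integral}
\cD\phi(z)-(-1)^j\cD\phi(\bar z)=\frac1{(2j)!}\int_{\bar z}^z\phi^{(2j+1)}(u)\,b_z(u)^j\,du.
\end{equation}

\begin{lemma}\label{lemma unique}
If $\phi\in\mathcal C(S)$ and $\cD\phi$ vanishes at the quadratic points of $S$, then $\phi=0$.
\end{lemma}

\begin{proof}
The functions $z$ and $\bar z$ are independent linear coordinates on the $\Q_p$-vector space $\Q_{p^2}$, which meets $S$ in a non-empty open set. Now $(z-\bar z)^j\cD\phi$ is a polynomial in $z-\bar z$ whose coefficients are locally analytic in $z$. So these coefficients vanish on some disc. The constant coefficient is $\phi$. Hence the rigid function $\phi^{(2j+1)}$ vanishes on $S$. Take $g_i=z-a_i$. The residues in \eqref{primitive} show that all $A_i$ are zero. So $\phi$ is rigid analytic, and therefore zero.
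\end{proof}

\subsection{Drinfeld's local system}
Identify a trace zero matrix $\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$ with the polynomial $\frac12(cT^2-2aT-b)$. Multiplication of polynomials makes $W$ the quotient of $\Sym^j\mathfrak{sl}_2$ by the multiples of the invariant quadratic tensor. For $a,b\in\mathfrak{sl}_2$, the number $\langle a^j,b^j\rangle$ is a polynomial with rational coefficients in $\tr(ab)$ and $a^2b^2$. So the quotient and its pairing make sense for the trace zero part of any quaternion algebra.

Let $\mathcal G$ be the universal special formal module over the formal model of $\Hp$ \cite{BC}. The endomorphisms of its rational Tate module which commute with the quaternionic action form a local system of quaternion algebras on $\Hp$. The construction above gives an $\SL_2(\Q_p)$-equivariant local system $\W$ with a pairing and an equivariant lattice.

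We use the pro-\'etale period sheaves $\BdR$ and $\OB$ of \cite{Scholze}, the latter completed for its filtration, and the sheaf $\Be\subseteq\BdR$ of Frobenius invariant crystalline periods. Let $\mathbf t$ be Fontaine's generator of $\Q_p(1)\subseteq\BdR$. The reduction of $\mathcal G$ is isogenous to a constant module with endomorphism algebra $\mathrm M_2(\Q_p)$. The comparison theorem for $p$-divisible groups (see \cite{SW}) therefore gives an equivariant isometry
\begin{equation}\label{comparison}
\W\otimes\Be\simeq W\otimes\Be.
\end{equation}
It induces a horizontal filtered isomorphism of $\W\otimes\OB$ with $\mathbb M=(W\otimes\cO)\otimes_\cO\OB$. Here $W\otimes\cO$ has the trivial connection, and $\Fil^i(W\otimes\cO)$ consists of the polynomials divisible by $(T-z)^{j+i}$; see \cite[Lemma 5.10]{IS} and \cite[Section 4]{Longo} for this filtration. The orthogonal complement of $\Fil^0(W\otimes\cO)$ is $\Fil^1(W\otimes\cO)$.

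Fix $\epsilon\in\Q_{p^2}^\times$ with $\bar\epsilon=-\epsilon$. At a quadratic point $z$, the vector $v_z=\epsilon^jb_z^j$ lies in $W\cap\Fil^0$. Under \eqref{comparison} it is a Galois invariant vector of $\W_z$, namely the $j$-th power of the quasi-endomorphism $\epsilon b_z$ of $\mathcal G_z$. The logarithm extends to a $\Q_p$-linear map $\log_p:H^1(K,\Q_p(1))\to K$. For a class $\xi$ with coefficients in $\W(1)$ defined near $z$, put
\[
\mathcal L_\xi(z)=\epsilon^{-j}\log_p\langle\xi(z),v_z\rangle.
\]
This does not depend on $\epsilon$, and $\mathcal L_{\gamma^*\xi}(z)=\mathcal L_\xi(\gamma z)$ for $\gamma\in\SL_2(\Q_p)$.

\subsection{The logarithm of an \'etale class}
The proof of the next proposition follows the usual method for computing pro-\'etale cohomology from the fundamental exact sequence, as in \cite{Bosco}. We need the exact sequences
\begin{gather}
0\to\Q_p(1)\to\mathbf t\Be\to\BdR/\Fil^1\to0,\label{fundamental}\\
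0\to\BdR/\Fil^1\to\OB/\Fil^1\xrightarrow{\ \nabla\ }(\OB/\Fil^0)\otimes\Omega^1\to0\label{Poincare}
\end{gather}
(see \cite{Bosco} and \cite[Section 6]{Scholze}). We also need \cite[Proposition 6.16]{Scholze}. For a standard affinoid $S$, it says that $H^i(S,\mathrm{gr}^r\OB)$ vanishes unless $r=0$ and $i\in\{0,1\}$. In these two cases it equals $\cO(S)$ and $\cO(S)\log\chi$, where $\chi$ is the cyclotomic character.

\begin{proposition}\label{prop local}
Let $S$ be a standard affinoid and $\xi\in H^1(S,\W(1))$. There is a unique $\phi\in\mathcal C(S)$ such that $\mathcal L_\xi=\cD\phi$. It has an expression \eqref{Coleman} in which $\phi_0$, $A_i\in W$ and $g_i$ do not depend on the branch of the logarithm.
\end{proposition}

\begin{proof}
Uniqueness is Lemma \ref{lemma unique}. For existence, view $\xi$ as a torsor under $\W(1)\subseteq\Fil^1\mathbb M$. Its image in $H^1(S,\Fil^1\mathbb M)$ has the form $A\log\chi$, with $A$ a section of $\Fil^1(W\otimes\cO)$. Since $\nabla$ kills $\W(1)$, the polynomial $A$ does not depend on $z$. Being divisible by $(T-z)^{j+1}$ for all $z$, it is zero. So there is a $\W(1)$-equivariant map
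\[
\lambda_\xi:\xi\longrightarrow\Fil^1\mathbb M.
\]
Its derivative $\nabla\lambda_\xi$ is invariant under $\W(1)$. By Griffiths transversality it is a global section of $\Fil^0(W\otimes\cO)\otimes\Omega^1$.

By \eqref{comparison}, $\xi$ induces a torsor $\mathcal T$ under $W\otimes\mathbf t\Be$. We have just seen that $\mathcal T$ becomes trivial over $W\otimes\OB$. Since $H^0(S,\OB/\Fil^0)=0$, the sequence \eqref{Poincare} shows that it becomes trivial over $W\otimes(\BdR/\Fil^1)$. By \eqref{fundamental}, $\mathcal T$ is also induced by a torsor $\eta$ under the constant sheaf $W(1)$.

The Picard group of $S$ is trivial, so $\eta=\sum A_i\otimes\{g_i\}$ with $A_i\in W$ and $g_i\in\cO(S)^\times$. To a compatible system $\tilde g$ of $p$-power roots of a unit $g$ we attach the section $\log([\tilde g]/g)$ of $\Fil^1\OB$. This gives a $W(1)$-equivariant map
\[
\lambda_\eta:\eta\longrightarrow W\otimes\Fil^1\OB,\qquad\nabla\lambda_\eta=-\sum A_i\,dg_i/g_i.
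\]
Extend $\lambda_\xi$ and $\lambda_\eta$ to equivariant maps $\mathcal T\to\mathbb M$. Their difference $f_0=\lambda_\eta-\lambda_\xi$ lies in $H^0(S,\mathbb M)=W\otimes\cO(S)$. Put $f=f_0+\sum A_i\log_pg_i$. Then $df=-\nabla\lambda_\xi$ takes values in $\Fil^0$.

Define $\phi(z)=\langle f(z),(T-z)^{2j}\rangle$, which has the form \eqref{Coleman}. As $df$ is orthogonal to $\Fil^1$, we have $\phi^{(i)}(z)=\langle f(z),\partial_z^i(T-z)^{2j}\rangle$ for $0\leq i\leq j$. These derivatives of $(T-z)^{2j}$ span $\Fil^0$, so that
\[
\cD\phi(z)=\langle f(z),b_z^j\rangle.
\]

Finally, restrict everything to a quadratic point $z$ and pair with $v_z$. We obtain two $\Q_p(1)$-torsors $\xi'$ and $\eta'$ over $K$ inside one torsor under $\mathbf tB_e$. Since $v_z\in\Fil^0$, the map $\lambda_\xi$ sends $\xi'$ into $\Fil^1B_{\mathrm{dR}}$. The map $\lambda_\eta$ sends $\eta'$ into $\Fil^1B_{\mathrm{dR}}$ as well. Choose points $a\in\xi'$ and $b\in\eta'$, and put $y=\langle f_0(z),v_z\rangle\in K$. Then
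\[
a-b=\lambda_\eta(a)-\lambda_\eta(b)\equiv\lambda_\eta(a)-\lambda_\xi(a)=y\pmod{\Fil^1B_{\mathrm{dR}}}.
\]
The class $\xi'-\eta'$ is represented by the cocycle $\sigma\mapsto(\sigma-1)(a-b)$. It is therefore the image of $y$ under the connecting map of \eqref{fundamental}, which is $p^{-s}\{\exp(p^sy)\}$ for large $s$. Hence
\[
\log_p\xi'=y+\log_p\eta'=\langle f(z),v_z\rangle=\epsilon^j\cD\phi(z).\qedhere
\]
\end{proof}

\section{Hecke relations on Shimura curves}\label{sec curves}

We apply Theorem \ref{thm algebraicity} to the square of a Shimura curve.

\subsection{The two uniformizations}
Let $\mathcal B$ be the indefinite quaternion algebra of discriminant $N^-p$, and let $\mathcal R$ be an Eichler order of level $N^+$ in $\mathcal B$. Let $\cX$ be the moduli stack over $\Q$ of abelian surfaces with an action of a maximal order of $\mathcal B$ and a $\Gamma_0(N^+)$-structure. Homomorphisms are understood to respect these data. The Tate module of the universal surface defines a local system $\W$ on $\cX$, as in Section \ref{sec local}.

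Over $\C$, the stack $\cX$ is the quotient of the upper half plane $\mathcal H_\infty$ by the elements of norm $1$ in $\mathcal R$. Over $K$, the \v{C}erednik--Drinfeld theorem identifies it with $\Gamma\backslash\Hp$, compatibly with Hecke correspondences \cite{BC}. The $p$-divisible group of the universal surface pulls back to $\mathcal G$, so the two local systems called $\W$ correspond.

Let $Z(m)$ be the divisor on $\cX\times\cX$ which classifies homomorphisms $x:A_2\to A_1$ of degree $m^2$. We give it the coefficient $m^j\Ad(x)\in\Hom(\W_{A_2},\W_{A_1})$. Its inverse image in $\mathcal H_\infty^2$ is the sum of the graphs $\{(xw,w)\}$ over the $x\in\mathcal R$ of norm $m$. Its inverse image in $\Hp^2$ is the same sum over the $x\in R$ of norm $m$.

Take $V=\mathcal B$, $Q=\nr$ and $M=\mathcal R$. Then $\D=\mathcal H_\infty^2$, and $\D_x$ is the graph of $x$. The spaces $X_M$ and $\cX\times\cX$ have a common finite \'etale cover, which is a component of a Shimura variety for $\mathrm{GSpin}(V)$. The space $\Har_{2j}(V)$ is spanned by the matrix coefficients of $x\mapsto\nr(x)^j\Ad(x)$. Hence $\E_{2j}=\Hom(\W,\W)$, with $\ev_x=\nr(x)^j\Ad(x)$. Note that $\kappa_{2j}(V)=2k$.

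\begin{proposition}\label{prop Hecke}
Let $c$ be a Hecke relation. There is a relation $\tilde c$ of weight $2k$ for $M$ such that $Z(\tilde c)=\sum c_mZ(m)$. The class $\xi_M(\tilde c)$ descends to a class $\xi_c$, defined over $\Q$, on the complement of this divisor in $\cX\times\cX$.
\end{proposition}

\begin{proof}
The lattice $M$ has level $Np$ and square determinant. So the component $g_0$ of index $\mu=0$ of any $g\in S_{2k}$ lies in $S_{2k}(\Gamma_0(Np))$.

Let $\ell\mid N^-p$. The operator $U_\ell^2$ acts by $\ell^{2j}$ on the $\ell$-new forms. By Deligne's bound, its eigenvalues on the $\ell$-old forms have absolute value $\ell^{2j+1}$. So the projector onto the $\ell$-new forms is $\pi_\ell(U_\ell^2)$ for a rational polynomial $\pi_\ell$ with $\pi_\ell(\ell^{2j})=1$. The linear form
\[
\tilde c(g)=\sum_mc_m\,a_m\Bigl(\prod_{\ell\mid N^-p}\pi_\ell(U_\ell^2)\,g_0\Bigr)
\]
on $\mathcal F$ is then a relation. An element of $\mathcal R$ whose norm is divisible by $\ell^2$ lies in $\ell\mathcal R$, and therefore $Z(\ell^2m)=\ell^{2j}Z(m)$. This gives $Z(\tilde c)=\sum c_mZ(m)$.

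The uniqueness in Proposition \ref{prop class} holds on every finite \'etale cover, and the divisors $Z(m)$ are defined over $\Q$. The descent follows from the Hochschild--Serre sequence.
\end{proof}

\subsection{CM points}\label{sub CM}
Let $z\in\Hp$ be a CM point with order $\cO$ of discriminant $D$. Choose $\sqrt D\in\Q_{p^2}$. Then $a=\sqrt D\,b_z$ is an element of $B$ with $a^2=D$, and it fixes $z$ and $\bar z$. The abelian surfaces $A_z$ and $A_{\bar z}$ have endomorphism ring $\cO$, and $a$ acts on both. By complex multiplication they are defined over $\bar\Q$, and the isomorphism classes of $(A_z,a)$ and $(A_{\bar z},a)$ are defined over the ring class field of $\cO$ (see \cite{BD}).

Let $(z_1,z_2)$ be a pair of CM points which is regular for the Hecke relation $c$. Let $a_1,a_2$ be the corresponding elements, and interpret $(D_1D_2)^{1/2}$ as $\sqrt{D_1}\sqrt{D_2}$. For $y_1\in\{z_1,\bar z_1\}$ and $y_2\in\{z_2,\bar z_2\}$ put
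\[
\alpha(y_1,y_2)=\bigl\langle\xi_c(y_1,y_2)\,a_2^j,\ a_1^j\bigr\rangle\in H^1(L,\Q_p(1)),
\]
where $L$ is a sufficiently large number field.

\begin{theorem}\label{thm Kummer}
The four classes $\alpha(y_1,y_2)$ belong to $H^\times\otimes\Q$.
\end{theorem}

\begin{proof}
Let $\tau\in\D$ be a point above $(A_{y_1},A_{y_2})$. The endomorphisms $a_1,a_2$ act on Betti homology through trace zero elements of $\mathcal B$, which we denote by the same letters. The image of $\alpha(y_1,y_2)$ in $\mathcal Q$ is $\Phi_M(\tau,P,\tilde c)$, where
\[
P(x)=\bigl\langle(xa_2x^\iota)^j,a_1^j\bigr\rangle\in\Har_{2j}(V)
\]
and $\iota$ is the main involution.

The operator $\delta(x)=a_1xa_2$ on $V$ is self-adjoint and satisfies $\delta^2=D_1D_2$. The function $P$ is a rational polynomial in $Q(x)$ and $\tr(\delta(x)x^\iota)$. The positive plane $\tau^\perp$ consists of the $x$ which intertwine the two complex structures, and these are real multiples of $a_1$ and $a_2$. So $\tau$ and $\tau^\perp$ are the two eigenspaces of $\delta$.

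If $D_1D_2$ is not a square, take $F=\Q(\delta)$, $V_0=V$ and $V_1=0$. If it is a square, take $F=\Q$, and let $V_0$ and $V_1$ be the negative and the positive eigenspace of $\delta$. In both cases $\tau\in\D_F$ and $P$ is $F$-invariant. By Theorem \ref{thm algebraicity}, $\alpha(y_1,y_2)$ lies in $\bar\Q^\times\otimes\Q$. It is fixed by $\Gal(\bar\Q/H)$, because $\xi_c$ and the isomorphism classes of the pairs $(A_{y_i},a_i)$ are fixed.
\end{proof}

\section{CM values of the Green function}\label{sec values}

It remains to compute the logarithms of these numbers. We keep the notation of \S\ref{sub CM}.

\subsection{The Coleman function of a Hecke relation}
For $x\in R$ of positive integral norm $m$, put $e(x)=c_mm^j\sqrt{D_2}^{\,j}$. Let $\Sigma$ be the set of points $xz_2$ and $x\bar z_2$ with $e(x)\neq0$. These points reduce to vertices of the Bruhat--Tits tree, finitely many to each vertex. Consider the class
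\[
\xi=\xi_c(\,\cdot\,,z_2)\,a_2^j-\xi_c(\,\cdot\,,\bar z_2)\,a_2^j
\]
on an open part of $\cX_K$, with coefficients in $\W(1)$. Its inverse image is a $\Gamma$-invariant class on $\Hp-\Sigma$, with divisor of residues
\begin{equation}\label{residues}
\sum_xe(x)\,\bigl([xz_2]-[x\bar z_2]\bigr)\otimes b_{xz_2}^j.
\end{equation}

Exhaust $\Hp-\Sigma$ by standard affinoids and apply Proposition \ref{prop local}. By uniqueness, the resulting functions glue to a function $\phi$ on $\Hp-\Sigma$ with $\cD\phi=\mathcal L_\xi$. By \eqref{covariance} and Lemma \ref{lemma unique}, we have $\phi|\gamma=\phi$ for all $\gamma\in\Gamma$.

\begin{lemma}\label{lemma singularity}
Let $y\in\Sigma$, let $e_yb_y^j$ be the residue of $\xi$ at $y$, and put $u=(z-y)/(z-\bar y)$. Then $\phi-e_yb_y^j\log_pu$ extends to an analytic function near $y$.
\end{lemma}

\begin{proof}
Choose a standard affinoid disc $S=\{|u|\leq\rho\}$ with $S\cap\Sigma=\{y\}$. The functions $b_y^ju^i$ with $|i|\leq j$ form a basis of $W\otimes K$. So on $S-\{y\}$ we can write
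\[
\phi=b_y^j\Bigl(\sum_{i\in\Z}\phi_iu^i+\sum_{|i|\leq j}d_iu^i\log_pu\Bigr),\qquad\phi_i,d_i\in K.
\]
Choose $\gamma\in\SL_2(\Q_p)$ fixing $y$ such that $u\circ\gamma=\beta u$, where the unit $\beta$ is not a root of unity. It acts on $\W_y$ by an isometry which fixes $v_y$.

We claim that $\gamma^*\xi-\xi$ extends to $S$, and that
\begin{equation}\label{value at y}
\mathcal L_{\gamma^*\xi-\xi}(y)=e_yC\log_p\beta.
\end{equation}
To see this, multiply $\xi$ by a power of $p$ so that it has coefficients in the equivariant lattice, and reduce modulo $p^s$. The class $\xi$ comes from an algebraic curve. So on a small punctured disc, depending on $s$, it equals $\xi_0+\{u\}\otimes e_yb_y^j$, where $\xi_0$ extends across $y$. There we have
\[
\gamma^*\xi-\xi=(\gamma^*\xi_0-\xi_0)+\{\beta\}\otimes e_yb_y^j.
\]
Thus the torsors modulo $p^s$ extend to $S$, uniquely and hence compatibly. At $y$, the first term on the right pairs to zero with $v_y$. This proves the claim.

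By Proposition \ref{prop local} for the disc $S$, and Lemma \ref{lemma unique} for annuli in $S$, the function $\phi|\gamma-\phi$ is rigid analytic on $S$. On the other hand it equals
\[
b_y^j\Bigl(\sum_i(\beta^i-1)\phi_iu^i+\sum_i\beta^id_iu^i\log_p\beta+\sum_i(\beta^i-1)d_iu^i\log_pu\Bigr).
\]
Hence $d_i=0$ for $i\neq0$, and $\phi_i=0$ for $i<-j$. By \eqref{covariance}, $\cD(b_y^ju^i)(y)=0$ for $i\geq-j$ with $i\neq0$. So $\cD(\phi|\gamma-\phi)(y)=d_0C\log_p\beta$, and \eqref{value at y} gives $d_0=e_y$.
\end{proof}

\subsection{The Poincar\'e series}
Define
\[
\Pi(z)=\sum_xe(x)\,b_{xz_2}(z)^{-k}.
\]
On a fixed affinoid, $b_w^{-1}$ tends uniformly to zero as the reduction of $w$ tends to infinity in the tree. So $\Pi$ is a rigid meromorphic modular form of weight $2k$ for $\Gamma$.

A rigid analytic modular form $h$ of weight $2k$ for $\Gamma$ has residues $\res_{(v,v')}(hA\,dz)$, for $A\in W$, along the annuli attached to the oriented edges $(v,v')$ of the tree. By the residue theorem, their sum over the neighbors $v'$ of a fixed vertex $v$ is zero. If all these residues vanish, then $h=0$, by the Poisson formula of Teitelbaum \cite{Teitelbaum}.

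\begin{proposition}\label{prop Poincare}
We have $\phi^{(2j+1)}=(2j)!\,C\,\Pi$.
\end{proposition}

\begin{proof}
By Bol's identity, the $(2j+1)$-st derivative intertwines the actions of weights $-2j$ and $2k$. In particular $\phi^{(2j+1)}$ has weight $2k$ for $\Gamma$. Transporting the formula $(u^j\log u)^{(2j+1)}=(-1)^jj!^2u^{-k}$ by the same identity, we get
\[
\Bigl(b_y^j\log_p\frac{z-y}{z-\bar y}\Bigr)^{(2j+1)}=(2j)!\,C\,b_y^{-k}.
\]
By \eqref{residues} and Lemma \ref{lemma singularity}, the modular form $h=\phi^{(2j+1)}-(2j)!\,C\,\Pi$ has no singularities.

Let $v$ be a vertex. Write $\phi$ as in Proposition \ref{prop local} on a large standard affinoid, and put
\[
\nu(v)=\sum_i\ord_v(g_i)A_i\in W,
\]
where $\ord_v$ is the Gauss valuation at $v$. Replacing $\log_p$ by the branch $\log_p+\ord_p$ adds the polynomial $\nu(v)$ to $\phi$ on all residue discs above $v$ which do not meet $\Sigma$. Since $\phi$ is unique and $\Gamma$-invariant for both branches, $\nu$ is well defined and $\nu(\gamma v)=\gamma\nu(v)$ for $\gamma\in\Gamma$.

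For $A\in W$, the form $b_w^{-k}A\,dz$ has poles only at $w$ and $\bar w$. These two points reduce to the same vertex, so the form has no residue along any edge. Hence $\Pi$ has no such residues either. With the appropriate orientation of the annuli, \eqref{primitive} gives
\begin{equation}\label{edge}
\res_{(v,v')}(hA\,dz)=(2j)!\sum_i\langle A_i,A\rangle\res_{(v,v')}\frac{dg_i}{g_i}=(2j)!\,\langle\nu(v')-\nu(v),A\rangle.
\end{equation}
It follows that $\nu(v)$ is the average of the values of $\nu$ at the neighbors of $v$.

Every $\Gamma$-equivariant function with this property is constant. Indeed, $\Gamma$ has finitely many orbits of vertices and preserves the rational structure of $W$ given by $B$, so it suffices to treat functions with rational values. As $B$ is definite, this rational structure carries a $\Gamma$-invariant Euclidean norm. The norm of the function attains its maximum, and strict convexity gives the assertion.

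So the residues \eqref{edge} vanish, and $h=0$.
\end{proof}

\subsection{The reciprocity law}

\begin{lemma}\label{lemma Schlafli}
For quadratic points $z,w$ with $z\neq w,\bar w$, we have
\[
\int_{\bar z}^zb_w(u)^{-k}\,b_z(u)^j\,du=-2\,\mathsf Q_j(t(z,w)).
\]
\end{lemma}

\begin{proof}
Both sides are unchanged when one M\"obius transformation is applied to the four points $z,\bar z,w,\bar w$. Send them to $1,-1,t,\infty$, where $t=t(z,w)$. The integral becomes
\[
-2^{-j}\int_{-1}^1\frac{(1-u^2)^j}{(t-u)^{j+1}}\,du.
\]
By Schl\"afli's formula this equals $-2\mathsf Q_j(t)$. Expanding in partial fractions shows that this formula is an identity in $\Q(t)+\Q(t)\log\frac{t+1}{t-1}$, so it also holds $p$-adically.
\end{proof}

\begin{theorem}\label{thm reciprocity}
For every branch of the logarithm,
\[
\log_p\frac{\alpha(z_1,z_2)\,\alpha(\bar z_1,\bar z_2)}{\alpha(z_1,\bar z_2)\,\alpha(\bar z_1,z_2)}=-2C\,(D_1D_2)^{j/2}\,G_c(z_1,z_2).
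\]
\end{theorem}

\begin{proof}
The points $z_1$ and $\bar z_1$ are not in $\Sigma$, and $a_1=\sqrt{D_1}\,b_{z_1}=-\sqrt{D_1}\,b_{\bar z_1}$. So the left side equals
\[
\log_p\langle\xi(z_1),a_1^j\rangle-\log_p\langle\xi(\bar z_1),a_1^j\rangle
=\sqrt{D_1}^{\,j}\bigl(\cD\phi(z_1)-(-1)^j\cD\phi(\bar z_1)\bigr).
\]
By \eqref{integral} and Proposition \ref{prop Poincare}, this is
\[
C\sqrt{D_1}^{\,j}\int_{\bar z_1}^{z_1}\Pi(u)\,b_{z_1}(u)^j\,du.
\]
The series $\Pi$ converges uniformly on every standard affinoid in $\Hp-\Sigma$. By the Mittag-Leffler decomposition, its Coleman integral can be computed term by term. Lemma \ref{lemma Schlafli} gives the result.
\end{proof}

Since $C$ is a non-zero rational number, Theorem \ref{intro main} follows from Theorems \ref{thm Kummer} and \ref{thm reciprocity}.

\end{document}
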